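\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tcov}{\tau_{\rm cov}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[How unlikely is a short cover time]{The free field determines how unlikely a short cover time is}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the lower tail of the cover time of an arbitrary finite graph in terms of its Gaussian free field.

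We define an explicit functional $Y$ of the field with the following property. Let $k\ge1$ and let $t$ be at least twice the number of vertices. If either $Y$ or the cover time of the stationary walk is at most $t$ with probability $e^{-k}$, then the other is at most $(1+\eps)t$ with probability at least $e^{-Ck}$. The constant $C$ depends only on $\eps$, and nothing is assumed about degrees, edge weights or hitting times.

It follows that the lower tail is stable under bounded changes of the weights, and that an $n$-vertex graph of bounded degree with an excluded minor is covered in $Mn$ steps with probability at most $\exp(-\lfloor ne^{-O(\sqrt M)}\rfloor)$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a finite connected loopless graph $G=(V,E)$ with $n\ge2$ vertices and a conductance $c_{xy}>0$ on each edge. We call $G$ \emph{unweighted} if all conductances are $1$. Put $d_x=\sum_y c_{xy}$, $\vol=\sum_x d_x$ and $\pi_x=d_x/\vol$. The random walk $X_t$ steps from $x$ to $y$ with probability $c_{xy}/d_x$, and its \emph{cover time} $\tcov$ is the number of steps it takes to see all of $V$. Benjamini, Gurel-Gurevich and Morris \cite{BGM}, and then Dubroff and Kahn \cite{DK}, gave worst-case upper bounds on $\P(\tcov\le t)$ for $t$ linear in $n$. Our aim is to estimate this probability from both sides, for each graph and each $t$.

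The answer involves the \emph{Gaussian free field} $\eta$. This is the random function on $V$, def\/ined up to an additive constant, whose density is proportional to $e^{-\cE(\eta)/2}$, where $\cE(f)=\sum_{xy\in E}c_{xy}(f_x-f_y)^2$. Let $\xi_e$, $e\in E$, be exponential variables of mean one, independent of each other and of all our fields. Say that a function $f$ \emph{spans} if the edges $xy$ with $2c_{xy}f_x^+f_y^+>\xi_{xy}$ connect $V$. Set $b_*=\sup\{b:\eta-b\text{ spans}\}$ and
$$Y=\frac12\sum_x d_x(\eta_x-b_*)^2,\qquad Y_0=\frac12\sum_x d_x(\eta_x-\min\eta)^2 .$$
If $\eta$ is extended along the edges by Brownian bridges, as in \cite{Lupu}, then $b_*$ is the highest level above which all the vertices are connected. In particular $Y_0\le Y$.

\begin{theorem}\label{main}
For every $\eps\in(0,1)$ there is $C=C(\eps)$ such that for every $G$, every $v\in V$ and every $t\ge2n$,
\begin{align}
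\P_v(\tcov\le t)&\ge C^{-1}\,\P\big(Y\le(1-\eps)t\big)^{C},\label{lower}\\
\P_\pi(\tcov\le t)&\le C\,\P\big(Y\le(1+\eps)t\big)^{1/C}.\label{upper}
\end{align}
The bound \eqref{upper} holds for all $t>0$. If $G$ is unweighted with degrees at most $D$, then the same statements hold with $Y_0$ in place of $Y$ and $C=C(\eps,D)$.
\end{theorem}

So the two bounds match for a stationary start and for the worst starting vertex. The factor $1\pm\eps$ is an essential part of the result: on a torus of dimension at least two, a constant factor in $t$ can change $\log\P(\tcov\le t)$ by a power of $n$. One cannot use $Y_0$ for all graphs. On a path with two edges, of conductances $1$ and $\theta\to0$, the variable $Y_0$ is tight while the stationary cover time tends to infinity.

We give two applications. The first is hard to see from the walk itself, since the perturbation changes the probability of a path by a factor exponential in its length.

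\begin{corollary}\label{stable}
For every $L$ there is $C$ such that if $c\le c'\le Lc$ are two systems of conductances on the same graph, then their stationary walks satisfy
$$\P'_{\pi'}(\tcov\le Ct)\ge C^{-1}\P_\pi(\tcov\le t)^C\qquad\text{for all }t>0 .$$
\end{corollary}

\begin{corollary}\label{minor}
For every $D$ and every graph $H$ there is $C$ such that if $G$ is unweighted, has degrees at most $D$ and has no $H$ minor, then
$$\P_v(\tcov\le Mn)\le\exp\big(-\lfloor ne^{-C\sqrt M}\rfloor\big)\qquad\text{for all }v\in V,\ M\ge1 .$$
In particular, the cover time of such graphs has order at least $n\log^2n$.
\end{corollary}

The usual link between the walk and the field is the generalized Ray--Knight theorem \cite{EKMRS}. It does not readily give \eqref{lower}, for two reasons. First, covering is deduced from it by subtracting probabilities, which yields nothing when they are small. Second, it measures time by the local time at one vertex, while a walk that covers early may have a very uneven occupation profile. We work instead with Laplace transforms and massive fields, which requires some definitions.

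For $\lambda>0$ let $Q_\lambda(f)=\cE(f)+\lambda\|f\|^2$, where $\|f\|^2=\sum_x d_xf_x^2$. Let $\phi^\lambda$ be the Gaussian field with density proportional to $e^{-Q_\lambda/2}$, and put
$$Z(\lambda)=\P(\phi^\lambda>0),\qquad p(\lambda)=\P(\phi^\lambda\text{ spans})\le Z(\lambda).$$
Inequalities between functions are always meant at every vertex. Call a positive function $z$ on $V$ \emph{$K$-connecting} if there is a random spanning tree $T$ whose marginals $\rho_e=\P(e\in T)$ satisfy
$$\int_1^\infty\sum_{xy\in E}(\rho_{xy}-t\,c_{xy}z_xz_y)^+\,\frac{dt}t\le K .$$

\begin{lemma}\label{mainlem}
For every $\eps\in(0,1)$ and $L\ge1$ there is $A_0$ with the following property. Suppose that $K\ge1$, that $Z(\lambda)\ge e^{-K}$, and that some $LK$-connecting function $z$ has $Q_\lambda(z)\le LK$. Then
$$\E_v(1+A\lambda)^{-\tcov}\ge e^{-(1+\eps)AK}\qquad\text{for all }A\ge A_0,\ v\in V .$$
\end{lemma}

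In Section \ref{sec:thm} we bound the same Laplace transform from above, relate $p(\lambda)$ to $Y$, and deduce Theorem \ref{main}. Section \ref{sec:lem} proves Lemma \ref{mainlem}. There we cover the graph by a Poisson collection of paths and then join the paths into a single walk at negligible cost. The covering step rests on Lemma \ref{slepian}, an inequality between covering probabilities and Gaussian orthant probabilities. It has no error term and is an equality for a single vertex, and it may have other uses. The corollaries are proved in Section \ref{sec:cor}.

We do not know the best dependence of $C$ on $\eps$, nor what should replace $Y$ for chains that are not reversible.

\subsection{Related Works}

The bound $\P_v(\tcov\le Mn)\le e^{-\alpha n}$ was proved in \cite{BGM} for bounded degree graphs, by Yehudayoff \cite{Yeh} for trees, and in \cite{DK} for all simple graphs. Matching bounds on the lower tail are known for particular graphs. For the two-dimensional torus with $n$ vertices, Comets, Gallesco, Popov and Vachkovskaia \cite{CGPV} showed that $\P(\tcov\le\gamma\E\tcov)=\exp(-n^{1-\sqrt\gamma+o(1)})$ for $\gamma\in(0,1)$. Thus the square root in Corollary \ref{minor} cannot be improved. For higher dimensions see Li, Shi and Xu \cite{LSX}. Jonasson and Schramm \cite{JS} used circle packings to show that $\E\tcov$ has order at least $n\log^2n$ on planar graphs of bounded degree.

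For general graphs, Ding, Lee and Peres \cite{DLP} proved that $\max_v\E_v\tcov$ has order $\vol\cdot(\E\max\eta)^2$. When hitting times are negligible, Ding \cite{Ding} found the sharp constant for trees and bounded degree graphs, and Zhai \cite{Zhai} did so in general, with an exponential concentration bound. These results locate the bulk of the distribution. Theorem \ref{main} extends the correspondence to the whole lower tail. We know of no earlier matching bounds for this tail on general graphs.

Among our tools, Lemma \ref{span} can also be read off from Dynkin's isomorphism \cite{Dyn} in Lupu's metric graph setting \cite{Lupu}, and is close in spirit to \cite{Zhai}. The Poisson collections of Section \ref{sec:lem} are finite versions of the tilted interlacements of Li and Sznitman \cite{LS}. Other borrowed ideas are credited where they appear.

\section{Proof of the main Theorem}\label{sec:thm}

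Let $\Gamma_\lambda$ be the covariance matrix of $\phi^\lambda$, that is, the inverse of the matrix of $Q_\lambda$. Its entries are positive, and $s_\lambda(x)=\Gamma_\lambda(x,x)^{1/2}$ satisfies $s_\lambda(x)^2\ge1/((1+\lambda)d_x)$. Expanding both sides shows that if $m=\Gamma_\lambda\mu$, then for every $f$,
\begin{equation}\label{ground}
Q_\lambda(mf)=\sum_{xy\in E}c_{xy}m_xm_y(f_x-f_y)^2+\sum_x\mu_xm_xf_x^2 .
\end{equation}
We write $\langle f,g\rangle=\sum_x f_xg_x$. The letter $\cN$ denotes a standard normal variable, and $c_\delta,C_\delta$ are positive constants depending only on $\delta$.

We use four standard facts about a centered Gaussian vector $\phi$ with density proportional to $e^{-Q/2}$; see \cite{Bog} for the first three.
\begin{itemize}
\item Decreasing the covariance, as a quadratic form, increases the probability of any symmetric convex set (Anderson).
\item If $\mathcal C$ is convex, then $y\mapsto\P((\phi,y)\in\mathcal C)$ is log-concave (Pr\'ekopa).
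\item If $F$ is $1$-Lipschitz for the norm $\sqrt Q$, then $\var F(\phi)\le1$ and $\P(F(\phi)\le\E F(\phi)-r)\le e^{-r^2/2}$ for $r\ge0$.
\item If the law of $\phi'$ has relative entropy at most $K$ with respect to that of $\phi$, then there is a coupling with $\E Q(\phi'-\phi)\le2K$ (Talagrand \cite{Tal}).
\end{itemize}

We begin with two upper bounds on the Laplace transform of $\tcov$.

\begin{lemma}\label{span}
For all $\lambda,\delta>0$ we have $p(\lambda)\ge c_\delta\big(\E_\pi(1+\lambda)^{-\tcov}\big)^{1+\delta}$.
\end{lemma}
\begin{proof}
Write $\phi=\phi^\lambda$ and let $\omega$ be the set of edges with $2c_{xy}\phi_x\phi_y>\xi_{xy}$. The joint density of $(\phi,\omega)$ is proportional to
$$e^{-(1+\lambda)\|\phi\|^2/2}\prod_{xy\notin\omega}e^{-c_{xy}|\phi_x\phi_y|}\prod_{xy\in\omega}2\big(\sinh(c_{xy}\phi_x\phi_y)\big)^+ .$$
It does not change when the sign of $\phi$ is flipped on a component of $\omega$.

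Fix $o\in V$. Let $\cA_U$ be the event that the component of $o$ contains $U$, and put $g_U(x)=\E[\phi_x\phi_o;\cA_U]$. Flipping the component of $x$ when it does not contain $o$ shows that $g_U(x)=g_{U\setminus\{x\}}(x)$.

The function $\phi_o\P(\cA_U\mid\phi)$ has the form $\phi_o^+F(\phi^+)-\phi_o^-F(\phi^-)$ with $F$ nonnegative and increasing, so it increases in every coordinate. Gaussian integration by parts therefore gives $g_U=\Gamma_\lambda\mu$ for some $\mu\ge0$. Equivalently, $\E_xg_U(X_1)\le(1+\lambda)g_U(x)$ for all $x$.

Hence, with $U_t=V\setminus\{X_0,\dots,X_t\}$, the process $(1+\lambda)^{-t}g_{U_t}(X_t)$ is a bounded supermartingale. Stopping it at $\tcov$ gives
$$\E_x\big[(1+\lambda)^{-\tcov}\Gamma_\lambda(X_{\tcov},o)\big]\le g_V(x)=2\E[\phi_x\phi_o;\phi\text{ spans}].$$
Average over $x$ and $o$ with respect to $\pi$. For every $y$ we have $\sum_o\pi_o\Gamma_\lambda(y,o)=1/(\lambda\vol)=\var\langle\pi,\phi\rangle$. So $\E_\pi(1+\lambda)^{-\tcov}\le2\E[\cN^2;\phi\text{ spans}]$, where $\cN=\sqrt{\lambda\vol}\,\langle\pi,\phi\rangle$. H\"older's inequality finishes the proof.
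\end{proof}

Let $\lambda_1\le\dots\le\lambda_{n-1}$ be the nonzero eigenvalues of $\cE$ relative to $\|\cdot\|^2$, and set $\Delta(\lambda)=\prod_j(1+\lambda/\lambda_j)^{-1/2}$.

\begin{lemma}\label{det}
For every $v$ we have $\E_v(1+\lambda)^{-\tcov}\le\Delta(\lambda)^2$.
\end{lemma}
\begin{proof}
For nonempty $U\subseteq V$, delete the rows and columns of $U$ from the matrices of $Q_0=\cE$ and $Q_\lambda$. Let $\Gamma_0^U,\Gamma_\lambda^U$ be the inverses of the resulting matrices, and let $W(U)=\det\Gamma^U_\lambda/\det\Gamma^U_0$, with $W(V)=1$.

Let $T_U$ be the hitting time of $U$, and let $x\notin U$. The walk from $x$ hits $U$ before returning to $x$ with probability $1/(d_x\Gamma_0^U(x,x))$. Decomposing at the last visit to $x$ and using Cramer's rule, we get
$$\E_x(1+\lambda)^{-T_U}\le\frac{\Gamma^U_\lambda(x,x)}{\Gamma^U_0(x,x)}=\frac{W(U)}{W(U\cup\{x\})}.$$
So $(1+\lambda)^{-t}/W(U_t\cup\{X_t\})$, observed at the $n$ times at which a vertex is first visited, is a supermartingale starting at $1$. Its last value is $(1+\lambda)^{-\tcov}/W(\{X_{\tcov}\})$. By eigenvalue interlacing, $W(\{x\})\le\Delta(\lambda)^2$ for every $x$.
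\end{proof}

The same two quantities control the Laplace transform of $Y$.

\begin{lemma}\label{laplace}
We have $\E e^{-\lambda Y}\ge p(\lambda)\Delta(\lambda)$, and for every $\delta>0$,
$$p(\lambda)\ge c_\delta\big(\E e^{-\lambda Y}\big)^{1+\delta},\qquad Z(\lambda)\ge c_\delta\big(\E e^{-\lambda Y_0}\big)^{1+\delta}.$$
\end{lemma}
\begin{proof}
Normalize $\eta$ by $\langle\pi,\eta\rangle=0$. Then $b_*\le0$ and $2Y=\|\eta\|^2+\vol\cdot b_*^2$. Let $\tilde\E$ denote expectation after tilting by the density $e^{-\lambda\|\eta\|^2/2}/\Delta(\lambda)$. Under the tilted law, $\eta+\cN/\sqrt{\lambda\vol}$ is distributed as $\phi^\lambda$, where $\cN$ is independent of the rest. With $\beta=|b_*|\sqrt{\lambda\vol}$ we obtain
$$p(\lambda)=\tilde\E\,\P(\cN>\beta\mid\beta),\qquad\E e^{-\lambda Y}=\Delta(\lambda)\,\tilde\E e^{-\beta^2/2}.$$
Now use $c_\delta e^{-(1+\delta)r^2/2}\le\P(\cN>r)\le e^{-r^2/2}$ for $r\ge0$, Jensen's inequality and $\Delta\le1$. For $Y_0$, replace $b_*$ by $\min\eta$.
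\end{proof}

Next we extract deterministic functions from a lower bound on $Z$ or $p$. The barycenter argument in the following proof is in the spirit of Milman and Pajor \cite{MP}.

\begin{lemma}\label{profile}
If $Z(\lambda)\ge e^{-K}$ and $A\ge1$, then there are $g,h\ge0$ with
\begin{align*}
Q_\lambda(g)&\le2K,&\P(\phi^{A\lambda}>-g)&\ge e^{-K},\\
Q_\lambda(h)&\le4K,&\P(|\phi^\lambda|<h)&\ge e^{-2K}.
\end{align*}
\end{lemma}
\begin{proof}
Let $\chi$ be centered Gaussian with covariance at most $\Gamma_\lambda$, and let $J$ be a log-concave function with values in $[0,1]$ and $\E J(\chi)\ge e^{-k}$. Let $\E'$ refer to the law of $\chi$ tilted by $J$, and put $y=\E'\chi$. Jensen's inequality gives
$$\log J(y)\ge\E'\log J(\chi)\ge\log\E J(\chi)\ge-k .$$
It also gives $\langle\theta,y\rangle\le\log\E'e^{\langle\theta,\chi\rangle}\le k+\frac12\langle\theta,\Gamma_\lambda\theta\rangle$ for every $\theta$. Taking $\theta=\Gamma_\lambda^{-1}y$ shows that $Q_\lambda(y)\le2k$.

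To get $g$, take $J(y)=\P(\phi^{A\lambda}>-y)$ and let $\chi$ have covariance $\Gamma_\lambda-\Gamma_{A\lambda}$. Then $\E J(\chi)=Z(\lambda)$, and we set $g=y^+$. To get $h$, take $J(y)=\P(|\phi^\lambda|<y)$ and let $\chi$ be an independent copy of $\phi^\lambda$. Then $\E J(\chi)=Z(\lambda)^2$, since $(\chi\pm\phi^\lambda)/\sqrt2$ are again independent copies of $\phi^\lambda$.
\end{proof}

The next lemma says that the standard deviation of the field becomes negligible when the mass is multiplied by a large constant. It is the reason that Theorem \ref{main} needs no assumption on hitting times.

\begin{lemma}\label{majorant}
If $K\ge1$ and $Z(\lambda)\ge e^{-K}$, then for all $A\ge1$ and $\delta>0$ there is $f\ge s_{A\lambda}$ with $Q_{A\lambda}(f)\le(\delta A+C_\delta)K$.
\end{lemma}
\begin{proof}
Write $Q,\Gamma,s,\phi$ for the objects of mass $A\lambda$, and take $h$ from Lemma \ref{profile}. Then $Q(h)\le4AK$, and $\P(|\phi|<h)\ge e^{-2K}$ by Anderson's inequality.

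Put $\theta=\sqrt{\delta/8}$ and $S=\{x:s_x>\theta h_x\}$. Let $m$ minimize $Q$ subject to $m\ge s$ on $S$. By Lagrange multipliers, $m=\Gamma\mu$, where $\mu\ge0$ is supported on $\{x\in S:m_x=s_x\}$. By \eqref{ground}, $\sum_x\mu_xy_x^2/s_x\le Q(y)$ for all $y$. Therefore
$$F(y)=\Big(\sum_x\frac{\mu_x}{s_x}\big((|y_x|-s_x/\theta)^+\big)^2\Big)^{1/2}$$
is $1$-Lipschitz for $\sqrt Q$. It vanishes when $|y|<h$, so concentration gives $(\E F(\phi))^2\le4K$ and $\E F(\phi)^2\le4K+1$. On the other hand,
$$\E F(\phi)^2=\E\big((|\cN|-1/\theta)^+\big)^2\sum_x\mu_xs_x=c_\delta Q(m).$$
So $f=m+\theta h\ge s$ has $Q(f)\le2Q(m)+2\theta^2Q(h)\le(C_\delta+\delta A)K$.
\end{proof}

\begin{lemma}\label{connecting}
There is an absolute constant $L_0\ge1$ such that if $K\ge1$ and $p(\lambda)\ge e^{-K}$, then some $K$-connecting $z$ has $Q_\lambda(z)\le L_0K$.
\end{lemma}
\begin{proof}
Let $\cS$ be the event that $\phi=\phi^\lambda$ spans. By Talagrand's inequality, the law of $\phi$ given $\cS$ is that of $\phi+\zeta$, for some $\zeta$ with $\E Q_\lambda(\zeta)\le2K$. The function $r_x=(\E\zeta_x^2)^{1/2}$ has $Q_\lambda(r)\le2K$, by the triangle inequality in $L^2$. Take $f$ from Lemma \ref{majorant} with $A=\delta=1$, and set $z=\sqrt2(r+f)$. Then $Q_\lambda(z)\le L_0K$ and
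$$\E[2c_{xy}\phi_x^+\phi_y^+\mid\cS]\le c_{xy}z_xz_y=:w_{xy}.$$

Let $I_{xy}$ indicate that $2c_{xy}\phi_x^+\phi_y^+>\xi_{xy}$. On $\cS$, choose a spanning tree among the edges with $I_e=1$, and let $\rho$ be its marginals given $\cS$. For any numbers $\theta_e\ge0$, conditioning on $\phi$ shows that
$$\E\exp\sum_{xy\in E}\big(\theta_{xy}I_{xy}-2c_{xy}\phi_x^+\phi_y^+(e^{\theta_{xy}}-1)\big)\le1 .$$
Restricting to $\cS$ and using Jensen's inequality gives $\sum_e\big(\theta_e\rho_e-w_e(e^{\theta_e}-1)\big)\le K$. For $\theta_e=\log^+(\rho_e/w_e)$ the summand equals $\int_1^\infty(\rho_e-tw_e)^+dt/t$.
\end{proof}

We need two facts about spanning trees. Let $\cT(w)=\sum_T\prod_{e\in T}w_e$ be their generating function. By the matrix-tree theorem, $\log\cT$ is concave, and it is clearly increasing. Jensen's inequality, used as in \cite{AGV}, then gives the following. If $T$ is a random spanning tree with random weights $\theta_e>0$, then
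\begin{equation}\label{concave}
\E[\theta_e;e\in T]\le w_e\text{ for all }e\quad\Longrightarrow\quad\log\cT(w)\ge\E\sum_{e\in T}\log\theta_e .
\end{equation}
The second fact is the observation behind the BEST theorem \cite{BEST}.

\begin{lemma}\label{stacks}
Give each point of a finite set a finite list of outgoing arrows. Suppose that each point has as many incoming as outgoing arrows, and that the last arrows of the points other than $v$ form a spanning tree directed towards $v$. Then the walk from $v$ that always takes the first unused arrow uses all the arrows and ends at $v$.
\end{lemma}
\begin{proof}
The walk can get stuck only at $v$, and then it has used all arrows into $v$. If it has used all arrows into the parent of $x$, then it has used the last arrow of $x$. So it has used all arrows out of $x$, and hence all arrows into $x$. Induct along the tree.
\end{proof}

The next lemma handles probabilities that are exponentially small in $t$.

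\begin{lemma}\label{short}
If $z$ is $K$-connecting, then $\P_v(\tcov\le2n)\ge e^{-5n-2K-2\|z\|^2}$.
\end{lemma}
\begin{proof}
Let $w_{xy}=c_{xy}z_xz_y$. Applying \eqref{concave} with $\theta_e=w_e/\rho_e$ gives $\log\cT(w)\ge-\sum_e\rho_e\log(\rho_e/w_e)\ge-K-n$. Direct all spanning trees towards $v$. There are at most $4^n$ in-degree sequences, so for one of them, say $(i_x)$, the class $\mathcal C$ of trees with these in-degrees has $w$-weight at least $4^{-n}\cT(w)$.

Generate the walk from independent lists of steps at the vertices. Ask that the first $i_x$ steps at the vertices $x$ together form the reversal of a tree in $\mathcal C$, and that the next steps at the vertices $x\ne v$ form a tree in $\mathcal C$. By Lemma \ref{stacks}, this implies $\tcov\le2n$. With $y_x=d_xz_x^2$, its probability is
$$\Big(\sum_{T\in\mathcal C}\prod_{e\in T}c_e\Big)^2\prod_x\frac{i_x!}{d_x^{i_x}}\prod_{x\ne v}\frac1{d_x}
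=\Big(\sum_{T\in\mathcal C}\prod_{e\in T}w_e\Big)^2\prod_x\frac{i_x!}{y_x^{i_x}}\prod_{x\ne v}\frac1{y_x}.$$
Since $i!/y^i\ge e^{-y}$ for all $i\ge0$, this is at least $16^{-n}\cT(w)^2e^{-2\|z\|^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We start with \eqref{upper}. Suppose that $\P_\pi(\tcov\le t)\ge e^{-k}$ with $k\ge1$. Then
\begin{equation}\label{lap}
\E_\pi(1+\lambda)^{-\tcov}\ge e^{-k-\lambda t}\qquad\text{for all }\lambda>0 .
\end{equation}
By Lemma \ref{span}, $Z(k/t)\ge e^{-C_1k}$ for an absolute constant $C_1\ge1$. Apply Lemma \ref{majorant} at mass $k/t$ and use $\|f\|^2\le Q_\lambda(f)/\lambda$. We find that for every $\delta>0$ there is $A_1=A_1(\delta)$ with
\begin{equation}\label{trace}
\|s_\lambda\|^2\le\delta t\qquad\text{for all }\lambda\ge A_1k/t .
\end{equation}
The derivative of $\log(1/\Delta(\lambda))$ is $\frac12\sum_j(\lambda+\lambda_j)^{-1}\le\|s_\lambda\|^2$. So Lemma \ref{det} and \eqref{lap} at mass $A_1k/t$, followed by \eqref{trace}, give
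$$\log(1/\Delta(\lambda))\le(1+A_1)k+\delta\lambda t\qquad\text{for all }\lambda\ge A_1k/t .$$
Take $\delta=\eps/4$ and $\lambda=Ak/t$, with $A$ large in terms of $\eps$. Lemmas \ref{laplace} and \ref{span} and \eqref{lap} now give $\E e^{-\lambda Y}\ge p(\lambda)\Delta(\lambda)\ge e^{-(1+3\delta)Ak}$. Hence
$$\P(Y\le(1+\eps)t)\ge e^{-(1+3\delta)Ak}-e^{-(1+4\delta)Ak}\ge\tfrac12e^{-2Ak}.$$
Choosing the smallest admissible $k$ proves \eqref{upper}. Since $Y_0\le Y$, it also holds for $Y_0$.

We turn to \eqref{lower}. Suppose that $\P(Y\le(1-\eps)t)\ge e^{-k}$ with $k\ge1$. Let $\lambda=A_2k/t$, with $A_2$ large in terms of $\eps$. Lemma \ref{laplace} with $\delta=\eps/4$ gives
$$p(\lambda)\ge e^{-K},\qquad\text{where }K=(1-\eps/2)\lambda t\ge1 .$$
Take $z$ from Lemma \ref{connecting}. By Lemma \ref{mainlem} with $\eps/4$ in place of $\eps$, for a large $A=A(\eps)$ we have
$$\E_v(1+A\lambda)^{-\tcov}\ge e^{-(1-\eps/4)A\lambda t}.$$
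If $A\lambda\le\eps/4$, then $\log(1+A\lambda)\ge(1-\eps/8)A\lambda$, and so
$$\P_v(\tcov\le t)\ge e^{-(1-\eps/4)A\lambda t}-e^{-(1-\eps/8)A\lambda t}\ge\tfrac12e^{-AA_2k}.$$
Otherwise $2n\le t\le4AA_2k/\eps$. Since $K\le A_2k$ and $\|z\|^2\le L_0K/\lambda\le L_0t$, Lemma \ref{short} gives $\P_v(\tcov\le t)\ge e^{-C(\eps)k}$. This proves \eqref{lower}.

Finally, let $G$ be unweighted with degrees at most $D$, and start from $Y_0$. Lemma \ref{laplace} now gives $Z(\lambda)\ge e^{-K}$. Take $f\ge s_\lambda$ from Lemma \ref{majorant} with $A=\delta=1$. If $\lambda\le1$, then $z=\sqrt{2D}f\ge1$. So $z$ is $0$-connecting, and $Q_\lambda(z)=O(DK)$. The case $A\lambda\le\eps/4$ then goes through with $A=A(\eps,D)$. In the other case $n\le C(\eps,D)k$, and following a depth-first tour gives $\P_v(\tcov\le2n)\ge D^{-2n}$.
\end{proof}

\begin{remark*}
The estimate \eqref{trace} already recovers the theorems of \cite{BGM,DK}. Indeed, $\|s_\lambda\|^2\ge n/(1+\lambda)$, so taking $t=Mn$ and $\delta=1/(2M)$ forces $k\ge Mn/A_1$. On a simple unweighted graph $\pi_v\ge n^{-2}$, so the starting vertex does not matter.
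\end{remark*}

\section{Proof of the main Lemma}\label{sec:lem}

Let $w$ be positive weights on $E$, and let $\nu\ge0$ be a nonzero function on $V$. Let $\hat X$ be the continuous-time walk that jumps from $x$ to $y$ at rate $w_{xy}$. While at $x$, it receives \emph{marks} at rate $\nu_x$. A \emph{piece} from $x$ is the path of $\hat X$ from $x$ up to the first mark.

Let $\hat\Gamma$ be the inverse of the matrix of the form
$$\hat Q(f)=\sum_{xy\in E}w_{xy}(f_x-f_y)^2+\sum_x\nu_xf_x^2 .$$
Then $\hat\Gamma\nu=1$. A piece from $x$ visits $y$ with probability $\hat\Gamma(x,y)/\hat\Gamma(y,y)$, and ends at $y$ with probability $\hat\Gamma(x,y)\nu_y$. Let $\varphi$ be the centered Gaussian field with covariance $\hat\Gamma$. For $u\ge0$, let $\Pi_u$ be a Poisson collection of independent pieces, in which the mean number of pieces from $x$ is $u\nu_x$.

\begin{lemma}\label{slepian}
Suppose that $\hat\Gamma(x,x)\le\sigma^2$ for all $x$. For real $\ell$, put $u(\ell)=-\sigma^2\log\P(\sigma\cN>\ell)$. Then for every $S\subseteq V$,
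$$\P(\Pi_{u(\ell)}\text{ covers }S)\ge\P(\varphi>-\ell\text{ on }S).$$
\end{lemma}
\begin{proof}
Let $F(\ell,U)=\P(\varphi>-\ell\text{ on }U)$ and $r=u'(\ell)=\E[\sigma\cN\mid\sigma\cN>\ell]$. This conditional mean increases with $\sigma$. Indeed, it equals $\sigma\kappa(\ell/\sigma)$, where the Gaussian hazard rate $\kappa$ satisfies $\kappa(y)>y^+$ and $0<\kappa'<1$. Consequently
\begin{equation}\label{hazard}
\E[r+\varphi_x\mid\varphi_x\le-\ell]\ge0\qquad\text{for all }x .
\end{equation}

Regard the first mark as a jump to a new state $\dagger$, put $\varphi_\dagger=0$, and define
$$H_U(x)=\E[r+\varphi_x;\ \varphi>-\ell\text{ on }U].$$
Given the rest of the field, the mean of $\varphi_x$ is the average of $\varphi$ after one jump from $x$. So $H_U$ is harmonic at every $x\in V\setminus U$. For $x\in U$ we have
$$H_{U\setminus\{x\}}(x)-H_U(x)=\E\big[(r+\varphi_x)\,\P(\varphi>-\ell\text{ on }U\setminus\{x\}\mid\varphi_x);\ \varphi_x\le-\ell\big].$$
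The conditional probability increases with $\varphi_x$, because all covariances are nonnegative. Two increasing functions of one real variable are positively correlated, so by \eqref{hazard} the right side is nonnegative.

It follows that if we run a piece and delete each vertex from $U$ as we visit it, then $H$ evaluated at the current position is a bounded submartingale. Writing $\omega$ for the range of the piece and stopping at $\dagger$, we get
$$r\,\E_xF(\ell,U\setminus\omega)\ge H_U(x)=rF(\ell,U)+\E[\varphi_x;\ \varphi>-\ell\text{ on }U].$$
Since $\hat\Gamma\nu=1$, differentiating the Gaussian density along constant functions gives $\partial_\ell F(\ell,U)=\E[\langle\nu,\varphi\rangle;\varphi>-\ell\text{ on }U]$. Therefore, for all $\ell$ and $U$,
\begin{equation}\label{generator}
u'(\ell)\sum_x\nu_x\big(\E_xF(\ell,U\setminus\omega)-F(\ell,U)\big)\ge\partial_\ell F(\ell,U).
\end{equation}

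Let $S_u$ be the part of $S$ not covered by $\Pi_u$. As $u$ grows this is a finite Markov chain, and the sum in \eqref{generator} is its generator applied to $F(\ell,\cdot)$. So $y\mapsto\E F(y,S_{u(\ell)-u(y)})$ is nonincreasing on $(-\infty,\ell]$. Its value at $\ell$ is $F(\ell,S)$, and its limit at $-\infty$ is $\P(S_{u(\ell)}=\emptyset)$.
\end{proof}

Here is the plan for the main Lemma. We choose $w$ and $\nu$ so that the discount factor $(1+A\lambda)^{-t}$ turns into a factor of about $e^{-1}$ per piece, and so that about $AK$ independent pieces have a reasonable chance to cover. We also arrange that the marks live on far fewer than $AK$ vertices. A small number of extra pieces then brings us to the setting of Lemma \ref{stacks}.

\begin{proof}[Proof of Lemma \ref{mainlem}]
Put $N=AK$, and write $Q,\Gamma,s,\phi$ for the objects of mass $A\lambda$. Note that $Q\le AQ_\lambda$. We use a parameter $\gamma\in(0,\eps/12)$, chosen at the end in terms of $\eps$. We then take $\delta$ small in terms of $\gamma$ and $L$, and $A_0$ large in terms of $\delta$ and $L$. The symbol $o(\cdot)$ refers to $\delta\to0$, uniformly in $G,v,\lambda,K$ and $A\ge A_0$. In particular, $K$ and $\delta^{-2}$ are $o(N)$.

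Take $g$ from Lemma \ref{profile}, so that $Q(g)\le2N$ and $\P(\phi>-g)\ge e^{-K}$.

\begin{claim}\label{sparse}
There is $\mu\ge0$, with support $B\ni v$, such that $m=\Gamma\mu$ satisfies
$$m\ge g+\delta z+s/\delta,\qquad Q(m)\le(2+o(1))N,\qquad\mu_xm_x\ge\delta^{-2}\ \text{ for }x\in B .$$
\end{claim}
\begin{proof}
By Lemma \ref{majorant} there is $f\ge s$ with $Q(f)\le\delta^4N$. Put $y=g+\delta z+2f/\delta$. Among all $\mu$ such that each $\mu_x$ is a nonnegative integer multiple of $1/(\delta s_x)$, choose one that minimizes $Q(y-m)$, where $m=\Gamma\mu$.

Adding $\alpha$ to $\mu_x$ changes $Q(y-m)$ by $\alpha^2s_x^2-2\alpha(y_x-m_x)$. Taking $\alpha=\pm1/(\delta s_x)$ shows that $m\ge y-s/\delta$ everywhere, and that $m\le y+s/\delta$ on the support of $\mu$. The first bound is the required lower bound on $m$. The second gives
$$Q(m)=\langle\mu,m\rangle\le\langle\mu,y+f/\delta\rangle\le\sqrt{Q(m)\,Q(y+f/\delta)},$$
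so $\sqrt{Q(m)}\le(\sqrt2+\delta\sqrt L+3\delta)\sqrt N$.

Finally, add $1/(\delta s_v)$ to $\mu_v$. This increases $m$, and adds at most $1/\delta$ to $\sqrt{Q(m)}$. On the support we have $\mu_xm_x\ge\mu_x^2s_x^2\ge\delta^{-2}$.
\end{proof}

From now on $w_{xy}=c_{xy}m_xm_y$ and $\nu_x=\mu_xm_x$. The total mass of $\nu$ is $|\nu|=Q(m)\le(2+o(1))N$, and so $|B|\le3\delta^2N$. By \eqref{ground} we may take $\varphi=\phi/m$. Thus $\hat\Gamma(x,x)\le\delta^2$ and $\P(\varphi>-1)\ge e^{-K}$. Lemma \ref{slepian} with $\sigma=\delta$ and $\ell=1$ gives
\begin{equation}\label{cover}
\P(\Pi_u\text{ covers }V)\ge e^{-K}\qquad\text{for some }u=\tfrac12+o(1).
\end{equation}

Since $\nu_x+\sum_yw_{xy}=(1+A\lambda)d_xm_x^2$, a piece at $x$ next jumps to $y$ with probability
$$\frac1{1+A\lambda}\cdot\frac{c_{xy}}{d_x}\cdot\frac{m_y}{m_x}.$$
The last factor cancels along closed paths. Let $\tau^+\ge\tcov$ be the first time at which $X$ has covered $V$ and is back at $v$, and define $\hat\tau^+$ in the same way for $\hat X$. Then
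\begin{equation}\label{doob}
\E_v(1+A\lambda)^{-\tau^+}=\P_v(\text{no mark before }\hat\tau^+)=\E_v\exp\Big(-\int_0^{\hat\tau^+}\nu(\hat X_t)\,dt\Big).
\end{equation}

For $x,y\in B$, let $a_{xy}=\nu_x\hat\Gamma(x,y)\nu_y$ be the mean number of pieces of $\Pi_1$ from $x$ to $y$. These numbers are symmetric. Let $\cT(a)$ be the generating function of spanning trees of the complete graph on $B$ with these weights.

\begin{claim}\label{trees}
$\cT(a)\ge e^{-o(N)}$.
\end{claim}
\begin{proof}
Let $\rho$ be the marginals witnessing that $z$ is $LK$-connecting. Put $R(t)=\sum_{e\in E}(\rho_e-tw_e)^+$ and $t_0=\delta^{-2}$. Since $m\ge\delta z$, we have $\int_{t_0}^\infty R(t)\,dt/t\le LK$.

We first turn light cuts of $B$ into light cuts of $G$. For a nonempty proper subset $P$ of $B$, let $a(P)=\sum_{x\in P,\,y\in B\setminus P}a_{xy}$. Let $q=\hat\Gamma(\nu1_P)$, so that $q_x$ is the probability that a piece from $x$ ends in $P$. Then
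\begin{equation}\label{flux}
a(P)=\sum_{x\in P}\nu_x(1-q_x)=\sum_{x\in B\setminus P}\nu_xq_x .
\end{equation}
Since $\hat Q(q)=\sum_{x\in P}\nu_xq_x$, we also have
$$\sum_{xy\in E}w_{xy}(q_x-q_y)^2\le\sum_{x\in P}\nu_xq_x(1-q_x)\le a(P).$$
The mean number of pieces of $\Pi_1$ that start in $P$, visit $x$ and end in $B\setminus P$ is $q_x(1-q_x)/\hat\Gamma(x,x)$. Hence $q_x(1-q_x)\le a(P)$ for every $x\in V$.

Suppose that $a(P)\le1/8$. Then $q$ takes no value in $[1/4,3/4]$. So the set $\partial$ of edges leaving $\hat P=\{q>1/2\}$ has $w$-weight at most $4a(P)$. By \eqref{flux} and $\nu\ge1$ on $B$, we have $\hat P\cap B=P$. Every spanning tree of $G$ therefore meets $\partial$, and
$$\sum_{e\in\partial}(\rho_e-tw_e)^+\ge1-4t\,a(P).$$
Disjoint sets $P$ give disjoint sets $\hat P$. Also, if $a(P)>1/8$ and $t\ge1$, then $1\le8t\,a(P)$. So every partition $\cP$ of $B$ into at least two parts satisfies
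\begin{equation}\label{partition}
|\cP|\le2R(t)+8t\sum_{P\in\cP}a(P)\qquad\text{for }t\ge1 .
\end{equation}

Now let each pair $e$ of points of $B$ appear at an independent exponential time $t_e$ of rate $a_e$. Let $\cP_t$ be the partition into components at time $t$, and let $T$ be the tree formed by the pairs that merge two components. Mergers occur at rate $\frac12\sum_{P\in\cP_t}a(P)$, where $a(B)=0$, and there are $|B|-1$ of them. By \eqref{partition},
$$\E\sum_{e\in T}\log^+(t_e/t_0)=\int_{t_0}^\infty\E(|\cP_t|-1)\,\frac{dt}t\le2LK+16|B| .$$
The density of $t_e$ is at most $a_e$, so $\theta_e=(2t_0)^{-1}\min\{1,(t_0/t_e)^2\}$ has mean at most $a_e$. Thus \eqref{concave} gives
$$\log\cT(a)\ge-|B|\log(2t_0)-4LK-32|B|\ge-o(N).\qedhere$$
\end{proof}

The \emph{divergence} of a collection of pieces is the vector in $\mathbb Z^B$ whose $x$ coordinate is the number of pieces starting at $x$ minus the number ending at $x$.

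Let $\Pi=\Pi_u$ be as in \eqref{cover}, and let $\Pi'$ be an independent copy of $\Pi_\delta$. Consider the event that $\Pi$ covers $V$ and that $\Pi'$ consists of exactly $|B|-1$ pieces which, viewed as arrows from start to end, form a spanning tree of $B$ directed towards $v$. Its probability is at least
$$e^{-K}e^{-\delta|\nu|}\delta^{|B|-1}\cT(a)\ge e^{-o(N)}.$$
The number of pieces in $\Pi$ is Poisson with mean at most $(1+o(1))N$. So we may also require that it is at most $(1+\gamma)N$, and the probability is still at least $e^{-o(N)}$.

Since $|B|=o(N)$, there are only $e^{o(N)}$ nonnegative integer vectors on $B$ with sum at most $2N$. We may therefore pass to a subevent $\cA$, with $\P(\cA)\ge e^{-o(N)}$, on which $\Pi$ has a fixed number $n_x$ of pieces from each $x\in B$, and $\Pi\cup\Pi'$ has a fixed divergence $\mathbf d$. On $\cA$ the total number of pieces is $j_0=\sum_xn_x+|B|-1\le(1+2\gamma)N$.

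One could cancel $\mathbf d$ with a reversed copy of the whole collection, but that would double the time. The next claim shows that far fewer pieces suffice.

\begin{claim}\label{balance}
There are integers $n'_x\ge0$ with $\sum_{x\in B}n'_x\le\gamma N$ such that independent pieces, $n'_x$ from each $x$, have divergence $-\mathbf d$ with probability at least $3^{-\gamma N}e^{-o(N)}$.
\end{claim}
\begin{proof}
Let $\mathsf P$ be the transition operator of the random walk on $\mathbb Z^B$ whose step is the divergence of one piece started from $\nu/|\nu|$. Since $a$ is symmetric, $\mathsf P$ is a self-adjoint contraction on $\ell^2(\mathbb Z^B)$. Given their number, the pieces of $\Pi\cup\Pi'$ are independent and start from $\nu/|\nu|$. Hence $\mathsf P^{j_0}(0,-\mathbf d)=\mathsf P^{j_0}(0,\mathbf d)\ge\P(\cA)$.

Carne's formula \cite{Carne} states that $\mathsf P^{j_0}=\E\,\mathsf T_{|\Sigma|}(\mathsf P)$, where $\Sigma$ is a sum of $j_0$ independent uniform signs and $\mathsf T_i$ is the $i$th Chebyshev polynomial. Each $\mathsf T_i(\mathsf P)$ has norm at most $1$. So the event $|\Sigma|>\gamma N$ contributes at most $2e^{-\gamma^2N/4}\le\frac12\P(\cA)$ to any entry.

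The absolute values of the coefficients of $\mathsf T_i$ sum to at most $3^i$. It follows that $\mathsf P^{j}(0,-\mathbf d)\ge\frac12\,3^{-\gamma N}\P(\cA)$ for some $j\le\gamma N$. Now fix the best starting points for these $j$ pieces.
\end{proof}

We can now assemble the walk. Give each $x\in B$ an infinite list of independent pieces from $x$. Starting at $v$, and always running the first unused piece at the current point, produces $\hat X$ together with its marks. At each $x$, let the first $n_x$ pieces play the role of $\Pi$, and the next $n'_x$ the role of the pieces in Claim \ref{balance}. If $x\ne v$, let the following piece play the role of $\Pi'$.

Conditioning $\Pi$ and $\Pi'$ on their starting points being those prescribed by $\cA$ can only increase the probability of $\cA$. So with probability at least $\P(\cA)\,3^{-\gamma N}e^{-o(N)}\ge e^{-2\gamma N}$, the listed pieces cover $V$ and satisfy the hypotheses of Lemma \ref{stacks}. In that case $\hat\tau^+$ comes no later than the $j$th mark, where $j=\lfloor(1+3\gamma)N\rfloor\le(1+\eps/4)N$.

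The integral of $\nu(\hat X_t)$ up to the $j$th mark is a sum of $j$ independent exponential variables of mean one. It exceeds $(1+\eps/2)N$ with probability at most $e^{-c_\eps N}$, where $c_\eps>0$ depends only on $\eps$. Choose $\gamma<c_\eps/3$. Since $N\ge A_0$ is large, \eqref{doob} gives
$$\E_v(1+A\lambda)^{-\tcov}\ge\big(e^{-2\gamma N}-e^{-3\gamma N}\big)e^{-(1+\eps/2)N}\ge e^{-(1+\eps)N}.\qedhere$$
\end{proof}

\section{Proof of the Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{stable}]
Primes refer to $c'$, and constants depend only on $L$. Suppose that $\P_\pi(\tcov\le t)\ge e^{-k}$ with $k\ge1$, and put $\lambda=k/t$. By Lemma \ref{span}, $p(\lambda)\ge e^{-K}$ with $K=C_1k$. Note that $Q_\lambda\le Q'_\lambda\le LQ_\lambda$.

The function $z$ of Lemma \ref{connecting} is also $K$-connecting for $c'$, and $Q'_\lambda(z)\le LL_0K$. Take $h$ from Lemma \ref{profile}, and let $\phi'$ be the field of mass $\lambda$ for $c'$. Shifting the density of $\phi'$ by $h$, and using symmetry and Anderson's inequality, we get
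$$Z'(\lambda)\ge\P(|\phi'-h|<h)\ge e^{-Q'_\lambda(h)/2}\,\P(|\phi'|<h)\ge e^{-(2L+2)K}.$$
So Lemma \ref{mainlem} gives $\E'_v(1+A\lambda)^{-\tcov}\ge e^{-C_2k}$ for all $v$, for some constants $A,C_2\ge1$.

If $A\lambda\le1$, then $(1+A\lambda)^{-Ct}\le e^{-Ck/2}$. Hence $\P'_v(\tcov\le Ct)\ge\frac12e^{-C_2k}$ for large $C$. Otherwise $t<Ak$, and comparing the probabilities of individual paths gives $\P'_{\pi'}(\tcov\le t)\ge L^{-Ak-1}e^{-k}$.
\end{proof}

For the rest of the paper $G$ is as in Corollary \ref{minor}, and positive constants $c,C$, which may change from line to line, depend only on $D$ and $H$. We may assume that $H$ is a complete graph on at least three vertices. We use two known facts about such graphs.
\begin{itemize}
\item The $k$th smallest eigenvalue of $\cE$ relative to $\sum_xf_x^2$ is at most $Ck/n$ (Kelner, Lee, Price and Teng \cite{KLPT}).
\item For every $r$, one can delete at most $Cn/\sqrt r$ vertices so that all remaining components have at most $r$ vertices. This is the usual iteration of the separator theorem of Alon, Seymour and Thomas \cite{AST}.
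\end{itemize}
For $U\subsetneq V$, let $\partial U$ be the set of vertices outside $U$ with a neighbor in $U$. Let $\eta^U$ be the free field with zero values outside $U$.

\begin{lemma}\label{rough}
If $r$ is large, $|\partial U|\le r^{0.6}$, and $W\subseteq U$ has at least $r/2$ vertices, then $\E\max_W\eta^U\ge c\log r$.
\end{lemma}
\begin{proof}
Fix $S\subseteq U$ with $|S|\ge r^{0.7}$. Form a graph $G'$ by making each vertex of $S$ the root of a new complete binary tree with $\ell\ge n^2$ vertices. Then $G'$ has no $H$ minor, has degrees at most $D+2$, and has at least $\ell|S|$ vertices.

In such a tree, an edge at depth $j$ has at most $2^{-j}\ell$ vertices below it. By Cauchy--Schwarz with weights $2^{j/2}$, the sum of $(f_x-f_{\rm root})^2$ over the tree is at most $3\ell$ times the energy of $f$ on the tree. Also $(f_x-f_y)^2\le n\cE(f)$ for $x,y\in V$. Writing $\cE'$ for the energy on $G'$, we obtain
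$$\sum_{x\in G'}f_x^2\le4\ell\sum_{x\in S}f_x^2+8\ell\,\cE'(f).$$
Combine this with the eigenvalue bound for $G'$. For $k\le c|S|$ the last term can be absorbed, and we get a $k$-dimensional space of functions on $G'$ with
\begin{equation}\label{steklov}
\cE'(f)\le\frac{Ck}{|S|}\sum_{x\in S}f_x^2 .
\end{equation}
By \eqref{steklov}, these functions are determined by their values on $S$.

Impose the conditions $f=0$ on $\partial U$ and $\sum_Sf_x=0$. This leaves dimension at least $k-|\partial U|-1$. For such $f\ne0$ we have $\cE(f1_U)\le\cE'(f)$, and hence
$$\var\Big(\sum_{x\in S}f_x\eta^U_x\Big)\ge\frac{(\sum_Sf_x^2)^2}{\cE(f1_U)}\ge\frac{|S|}{Ck}\sum_{x\in S}f_x^2 .$$
By the min-max principle, the covariance form of $\eta^U$ on the zero-sum functions on $S$ has trace at least
$$\sum_{|\partial U|+2\le k\le c|S|}\frac{|S|}{Ck}\ge c|S|\log r .$$
This trace equals $\frac1{2|S|}\sum_{x,y\in S}\var(\eta^U_x-\eta^U_y)$.

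So in the metric $\var(\eta^U_x-\eta^U_y)^{1/2}$, every set of at least $r^{0.7}$ vertices of $U$ has diameter at least $c\sqrt{\log r}$. A greedy choice then gives at least $r^{0.3}/2$ vertices of $W$ at mutual distance at least $\frac c3\sqrt{\log r}$. Sudakov's inequality says that $j$ centered Gaussian variables at mutual distance at least $\theta$ have expected maximum at least a constant times $\theta\sqrt{\log j}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{minor}]
Let $r$ be a large integer with $r\le n/4$. Delete $O(n/\sqrt r)$ vertices as above. Gather the components into groups of between $r$ and $2r$ vertices, with fewer than $r$ vertices left over. There are at least $n/(4r)$ groups $U$, and $\sum|\partial U|=O(n/\sqrt r)$. Keep those with $|\partial U|\le r^{0.6}$; there are at least $n/(8r)$ of them.

Pin $\eta$ at a deleted vertex and condition on its values outside the kept groups. On each kept group, $\eta=\chi+\eta^U$, where $\chi$ is determined by the conditioning and the fields $\eta^U$ are independent. Let $W$ consist of $\lceil|U|/2\rceil$ vertices of $U$ at which $\chi$ is lowest, and let $W'=U\setminus W$. Put
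$$\Xi_U=\frac1{|W'|}\sum_{x\in W'}\eta^U_x-\min_W\eta^U .$$
Then $\sum_{x\in U}(\eta_x-\min\eta)^2\ge|W'|(\Xi_U^+)^2$. By Lemma \ref{rough} and symmetry, $\E\Xi_U\ge c\log r$.

The variable $\Xi_U$ is a maximum of centered Gaussian variables, so it exceeds half its mean with probability at least $\P(\cN>2)$. Indeed, if one of these variables has standard deviation above $\frac14\E\Xi_U$, then that variable alone suffices. Otherwise $\var\Xi_U\le\frac1{16}(\E\Xi_U)^2$, and Chebyshev's inequality applies.

By independence, $\P(Y_0\le cn\log^2r)\le e^{-cn/r}$. Take $r=\lceil e^{C_1\sqrt M}\rceil$, with $C_1$ so large that $c\log^2r\ge2M$. Since $\pi_v\ge1/(Dn)$, Theorem \ref{main} gives
$$\P_v(\tcov\le Mn)\le Cn\,e^{-cn/r}\qquad\text{whenever }n\ge4r .$$
Finally, write $n=xy$ with $y=e^{C_2\sqrt M}$. If $x<1$, there is nothing to prove. If $x\ge1$ and $C_2$ is large, then $n\ge4r$ and the last bound is at most $Cxy\,e^{-x\sqrt y}\le e^{-x}$.
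\end{proof}

\medskip
\noindent{\bf Legend:}

$\eta$ - the free field; $Y,Y_0$ - its two functionals

$Q_\lambda=\cE+\lambda\|\cdot\|^2$ - the energy with mass $\lambda$

$\phi^\lambda,\Gamma_\lambda,s_\lambda$ - the massive field, its covariance and its standard deviation

$Z(\lambda),p(\lambda)$ - the probabilities that $\phi^\lambda$ is positive and that it spans

$\Delta(\lambda)=\prod_j(1+\lambda/\lambda_j)^{-1/2}$

$\cT(w)$ - the total $w$-weight of spanning trees

$\nu,B$ - the rate of marks and its support

$\Pi_u$ - the Poisson collection of pieces at level $u$

\end{document}
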